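# Nodal intersections and $L^4$ restriction for eigenfunctions on the 2-torus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a real Laplace eigenfunction on a flat 2-torus, with large eigenvalue $\lambda^2$, changes sign at least $c\lambda$ times along any *fixed* $C^2$ arc that is not a geodesic. This settles a conjecture of Bourgain and Rudnick [BR3]. The main step is an $L^4$ bound on curved arcs that is uniform in $\lambda$. On rational tori, both results hold with an arbitrary bounded potential.

**Contents**

1. Introduction and statement of the theorem
2. Separation of chords and exceptional pairs
3. Fourth moment and reduction to two-term sums
4. Singular set and effective Hill operator
5. Proof of the Theorem

## 1. Introduction and statement of the theorem

Let $\Lambda\subset\mathbb R^2$ be a lattice and $\mathbb T$ the flat torus with characters $e^{i\xi\cdot x}$, $\xi\in\Lambda$. We study real solutions of
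$$(-\Delta+V)\phi=\lambda^2\phi,\qquad \|\phi\|_2=1,\tag{1.1}$$
where $V\in L^\infty(\mathbb T)$ is real and $\|\cdot\|_2$ refers to the Haar probability measure. We call $\mathbb T$ *rational* if $|\xi|^2/|\eta|^2\in\mathbb Q$ for all nonzero $\xi,\eta\in\Lambda$. The main example is the square torus, $\Lambda=\mathbb Z^2$.

An *arc* is a $C^2$ map $\gamma:[0,L]\to\mathbb T$ of unit speed, which we lift to $\mathbb R^2$ when convenient. It carries the probability measure $d\sigma=dt/L$. Let $N(\phi,\gamma)$ be the number of sign changes of $\phi\circ\gamma$. An arc is *regular* if, for some $\kappa>0$,
$$\kappa\le|\gamma''|\le2\kappa,\qquad \kappa L\le1,\qquad L\le 1.\tag{1.2}$$
Its *width* is then $\omega=\kappa L^2\le 1$.

**Theorem.** *Assume that $V=0$ or that $\mathbb T$ is rational. Let $\phi$ satisfy (1.1) with $\lambda\ge\lambda_0$.*

*(a) If $\gamma$ is not a geodesic segment, then*
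$$N(\phi,\gamma)\ge c\lambda.\tag{1.3}$$

*(b) If the curvature of $\gamma$ vanishes nowhere, then*
$$c\le\|\phi\|_{L^1(\sigma)}\le\|\phi\|_{L^4(\sigma)}\le C.\tag{1.4}$$

*(c) If $V=0$, then every regular arc of width $\omega\ge\lambda^{-1/1000}$ satisfies*
$$N(\phi,\gamma)\ge c\,\omega\lambda.\tag{1.5}$$

*In (a, b) the positive constants $c,C,\lambda_0$ depend only on $\mathbb T,V,\gamma$. In (c), $c$ is absolute and $\lambda_0$ depends only on $\mathbb T$.*

Neither the hypothesis in (a) nor the factor $\omega$ in (c) can be improved. By Minkowski's theorem there are infinitely many $\xi\in\Lambda$ with $|\xi\cdot\gamma'(0)|\le1$. For these, $\cos(\xi\cdot x)$ has $O(1)$ sign changes if $\gamma$ is a segment, and $O(1+\omega|\xi|)$ if $\gamma$ is regular.

For analytic data, the lower bound in (1.4) and Jensen's formula also bound the number of zeros from above. This gives

**Corollary.** *In the setting of (a), assume that $\gamma$ and $V$ are real analytic. Then*
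$$c\lambda\le\#\{t\in[0,L]\mid\phi(\gamma(t))=0\}\le C\lambda.\tag{1.6}$$

*Motivation and earlier results.*

The first motivation is nodal geometry. An eigenfunction oscillates at scale $1/\lambda$, so its nodal set should cross a curve about $\lambda$ times unless it runs parallel to the curve. Take $V=0$ on the square torus and $\gamma$ of nowhere zero curvature. For analytic $\gamma$, Bourgain and Rudnick [BR2] proved that the number of intersections lies between $c_\epsilon\lambda^{1-\epsilon}$ and $C\lambda$. The upper bound follows the method of Toth and Zelditch [TZ].

In [BR3] they conjectured the lower bound $c\lambda$ for smooth $\gamma$, and proved the lower bound
$$c\lambda/B_\lambda^{5/2}.\tag{1.7}$$
Here $B_\lambda$ is the largest number of lattice points on an arc of length $\lambda^{1/2}$ of the circle of radius $\lambda$. Since $B_\lambda=O(\log\lambda)$, this gives $c\lambda(\log\lambda)^{-5/2}$ for all eigenvalues. It gives $c\lambda$ for almost all of them. The Theorem proves the conjecture for every eigenvalue.

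The second motivation is the size of restrictions. On a general surface, the $L^4$ norm of an eigenfunction on a curve can be of order $\lambda^{1/4}$ [BGT]. On the square torus with $V=0$, the $L^2$ norm on a curved arc is bounded above and below [BR1]. See [BGSZ] for more general measures. The $L^4$ bound in [BR3] is $CB_\lambda^{1/4}$.

Norms over the whole square torus are bounded for $p\le4$ by Zygmund [Zy], and for $p<6$ by recent work, see [XZ]. Those estimates concern *exact* additive relations between frequencies. On a curve, *approximate* relations contribute as well, and this is how $B_\lambda$ enters.

The boundedness of $B_\lambda$ is a conjecture of Cilleruelo and Granville [CG]. The theorem of Cilleruelo and Córdoba [CC] covers arcs of length $\lambda^{1/2-\epsilon}$ and just misses it. We neither prove nor use this conjecture.

*Method of the proof.*

To handle the potential, we take our scheme from Wang's work [W] on localization for the periodic Schrödinger operator. There, Jarník's separation of lattice points [J] breaks the resonant frequencies into distant clusters of bounded size. A singular set is removed, and the remaining clusters are treated one at a time.

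For the $L^4$ bound, we prove a similar separation for the frequencies of $|\phi|^2$, which are the *chords* $z-w$ of the circle. In sect. 2 we remove an exceptional family of chords, with boundedly many at each lattice point. The others are separated at scale $\lambda^{1/100}$, up to bounded multiplicity.

The new point is the following dichotomy for short chords. If $z$ and $w$ have a large common divisor, then the divisors belonging to nearly equal chords are nearly coprime. They all divide $\lambda^2$, so there are few such chords. If the common divisor is small, a variant of the argument of [CC] leaves boundedly many $w$ for each $z$.

The exceptional chords contribute a bounded function to $|\phi|^2$, and the others are almost orthogonal on $\gamma$. This gives the $L^4$ bound in sect. 3, in fact for any measure with power Fourier decay.

With a potential, the $L^2$ lower bound needs a separate argument, given in sect. 4. The geometric singular set of [W] appears there. Near it the equation reduces to a Hill equation with an averaged potential, as in the control theory on tori [BZ]. The passage from $L^4$ to $L^1$ to sign changes in sect. 5 follows the strategy of [BR3].

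## 2. Separation of chords and exceptional pairs

Identify $\mathbb R^2$ with $\mathbb C$. For $\lambda>0$ let
$$S_\lambda=\{z\in\Lambda\mid|z|=\lambda\},\qquad r=\#S_\lambda,\qquad H=\lambda^{1/100}.\tag{2.1}$$
We begin with some standard facts.

**Lemma 2.1.** *If $\mathbb T$ is rational, a rotation and dilation map $\Lambda$ into the ring of integers $\mathcal O$ of an imaginary quadratic field. If $\mathbb T$ is not rational, then $r\le4$. In both cases, with constants depending on $\Lambda$,*
$$r\le C_\epsilon\lambda^\epsilon\quad\text{for all }\epsilon>0,\tag{2.2}$$
$$\operatorname{diam}\{z_1,z_2,z_3\}\ge c\lambda^{1/3}\quad\text{for distinct }z_1,z_2,z_3\in S_\lambda.\tag{2.3}$$

*Proof.* Up to similarity, $\Lambda=\mathbb Z+\mathbb Z\tau$. In the rational case $|\tau|^2$ and $\operatorname{Re}\tau$ are rational. So $\tau$ is imaginary quadratic and $d\Lambda\subset\mathcal O$ for some integer $d\geq 1$. The number of elements of $\mathcal O$ of norm $n$ is at most $6$ times the number of divisors of $n$, which gives (2.2).

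In the other case, write $|z|^2=\sum_j\theta_jQ_j(z)$. Here the $\theta_j$ are linearly independent over $\mathbb Q$, and the $Q_j$ are rational quadratic forms on $\Lambda$, not all proportional. Each $Q_j$ takes a constant value $c_j$ on $S_\lambda$. We may assume that $c_1\neq0$ and that $Q_2$ is not a multiple of $Q_1$. The nonzero form $c_2Q_1-c_1Q_2$ vanishes on $S_\lambda$. So $S_\lambda$ lies on at most two lines and $r\le4$.

Finally, (2.3) is Jarník's observation. The product of the sides of the triangle $z_1z_2z_3$ is $4\lambda$ times its area, and the area is at least half the covolume of $\Lambda$. $\square$

The main result of this section is the following separation property of chords.

**Proposition 2.2.** *Let $\lambda\ge\lambda_0(\Lambda)$ and let $Q\subset S_\lambda$ lie in a quarter of the circle. The ordered pairs of distinct points of $Q$ can be divided into two sets $\mathcal E$ and $\mathcal G$ such that*

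- *$\mathcal E$ is symmetric, and for each $z$ there are at most $16$ points $w$ with $(z,w)\in\mathcal E$;*
- *any subset of $\mathbb R^2$ of diameter at most $H$ contains $z-w$ for at most $353$ pairs $(z,w)\in\mathcal G$.*

If $\mathbb T$ is not rational, we put all pairs in $\mathcal E$. Otherwise we apply the similarity of Lemma 2.1, which multiplies all lengths by a constant. It then suffices to treat the case
$$\Lambda\subset\mathcal O,\qquad\lambda\ge2^{128},\qquad\text{with }\lambda^{1/64}\text{ in place of }H.\tag{2.4}$$
We assume (2.4) for the rest of this section. We may also assume $S_\lambda\ne\emptyset$, so that $n=\lambda^2$ is an integer.

Let $\Omega$ be the set of prime ideal powers $\mathfrak p^j$, $j\ge1$, that divide $n\mathcal O$. Give $\mathfrak p^j$ the mass
$$\nu(\{\mathfrak p^j\})=\frac{\log\operatorname{Norm}\mathfrak p}{\log n}.$$
Each $z\in S_\lambda$ divides $n=z\bar z$. Let $\Omega_z\subset\Omega$ be the set of prime powers dividing $z$. Unique factorization of ideals gives
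$$\nu(\Omega)=2,\qquad\nu(\Omega_z)=1.\tag{2.5}$$

Suppose $v\ne0$ is an integer combination of $z_1,\dots,z_s\in S_\lambda$. Every prime power dividing all the $z_i$ divides $v$. Hence
$$\nu(\Omega_{z_1}\cap\dots\cap\Omega_{z_s})\le\frac{\log|v|^2}{\log n}=\log_\lambda|v|.\tag{2.6}$$
Define $u_z=\mathbf 1_{\Omega_z}-\frac12\in L^2(\nu)$. From (2.5, 2.6), for $z\neq w$,
$$\|u_z\|^2=\tfrac12,\qquad\langle u_z,u_w\rangle=\nu(\Omega_z\cap\Omega_w)-\tfrac12\le\log_\lambda|z-w|-\tfrac12.\tag{2.7}$$

The next lemma is a case of the theorem of [CC], with their argument written in the form of Plotkin's bound for codes.

**Lemma 2.3.** *A subset of $S_\lambda$ of diameter at most $\lambda^{15/32}$ has at most $17$ points.*

*Proof.* If it has $m$ points, (2.7) gives
$$0\le\Big\|\sum u_z\Big\|^2\le\frac m2-\frac{m(m-1)}{32}.\qquad\square$$

We also need the fact that a long chord determines its endpoints stably.

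**Lemma 2.4.** *Let $z,w,z',w'\in Q$, and suppose $k=z-w$ and $k'=z'-w'$ are nonzero. Then*
$$\max(|z-z'|,|w-w'|)\le4\lambda\frac{|k-k'|}{|k|}.\tag{2.8}$$
*In particular, distinct pairs have distinct chords.*

*Proof.* Since $\bar z=\lambda^2/z$ on the circle, we have $zw=-\lambda^2k/\bar k$, and similarly for $z'w'$. Therefore
$$|z'w'-zw|=\lambda^2\frac{2|\operatorname{Im}(k'\bar k)|}{|k||k'|}\le2\lambda^2\frac{|k-k'|}{|k|}.$$
Now use the identity
$$(z'-z)(z'+w)=z'(k'-k)+z'w'-zw.$$
As $|k|\le2\lambda$, the right side has modulus at most $4\lambda^2|k-k'|/|k|$. As $z'$ and $w$ lie in a quarter of the circle, $|z'+w|\ge\lambda$. This bounds $|z-z'|$. Reversing both pairs bounds $|w-w'|$. $\square$

*Proof of Proposition 2.2.* Define
$$\mathcal E=\{(z,w)\in Q^2\mid0<|z-w|\le\lambda^{9/16},\ \nu(\Omega_z\cap\Omega_w)\le\tfrac14\},\tag{2.9}$$
and let $\mathcal G$ consist of the other pairs of distinct points.

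Fix $z$ and let $w_1,\dots,w_m$ be the points with $(z,w_i)\in\mathcal E$. Their mutual distances are at most $2\lambda^{9/16}\le\lambda^{19/32}$. So (2.7) gives
$$\langle u_z,u_{w_i}\rangle\le-\tfrac14,\qquad\langle u_{w_i},u_{w_j}\rangle\le\tfrac3{32}\quad(i\ne j).$$
By the Cauchy–Schwarz inequality,
$$\frac{m^2}{16}\le\Big\langle u_z,\sum_iu_{w_i}\Big\rangle^2\le\frac12\Big(\frac m2+\frac{3m^2}{32}\Big).\tag{2.10}$$
Thus $m\le16$.

Now consider pairs $(z_i,w_i)\in\mathcal G$ whose chords $k_i$ lie in a set of diameter at most $\lambda^{1/64}$. Each is of at least one of the following two types.

(i) $|k_i|>\lambda^{9/16}$. By (2.8), the points $z_i$ of such pairs form a set of diameter at most $4\lambda^{29/64}\le\lambda^{15/32}$. So do the points $w_i$. By Lemma 2.3 there are at most $17^2=289$ such pairs.

(ii) The set $B_i=\Omega_{z_i}\cap\Omega_{w_i}$ has $\nu(B_i)>1/4$. For $i\neq j$, the difference $k_i-k_j$ is nonzero by Lemma 2.4, and it is an integer combination of $z_i,w_i,z_j,w_j$. So (2.6) gives $\nu(B_i\cap B_j)\le1/64$. If there are $m$ such pairs, (2.5) yields
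$$\frac{m^2}{16}\le\Big(\int\sum_i\mathbf 1_{B_i}\,d\nu\Big)^2\le2\int\Big(\sum_i\mathbf 1_{B_i}\Big)^2d\nu\le2\Big(m+\frac{m^2}{64}\Big).\tag{2.11}$$
Thus $m\le64$.

The total is at most $289+64=353$. $\square$

## 3. Fourth moment and reduction to two-term sums

In this section $\Lambda$ is arbitrary and there is no potential. For a probability measure $\mu$ on $\mathbb T$, write $\hat\mu(v)=\int e^{iv\cdot x}d\mu$ for $v\in\Lambda$. We allow slowly varying coefficients, which will be needed for (1.5).

**Proposition 3.1.** *Let $\lambda\ge\lambda_0(\Lambda)$ and*
$$f(x)=\sum_{z\in S_\lambda}P_z(x)e^{iz\cdot x},\tag{3.1}$$
*where the $P_z$ are trigonometric polynomials on $\mathbb T$ with frequencies of length at most $H/16$. Let $p_z$ be the supremum of $|P_z|$ on the support of $\mu$. Let $W$ be the sum of the absolute values of the coefficients of all the $P_z$. Then, with $C$ absolute,*
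$$\int|f|^4d\mu\le C\Big(\sum_zp_z^2\Big)^2+CW^4\sup_{|v|\ge H/4}|\hat\mu(v)|.\tag{3.2}$$

*Proof.* By the triangle inequality we may restrict the sum to a set $Q$ as in Proposition 2.2. Write $|f|^2=F_1+F_2$, where
$$F_2=\sum_{(z,w)\in\mathcal G}P_z\overline{P_w}\,e^{i(z-w)\cdot x}.$$
On the support of $\mu$,
$$|F_1|\le\sum_zp_z^2+\sum_{(z,w)\in\mathcal E}p_zp_w\le17\sum_zp_z^2.$$

Expand $\int|F_2|^2d\mu$ as a double sum over pairs with chords $k$ and $k'$. For each pair, at most $353$ pairs satisfy $|k-k'|\le H/2$. Using $2ab\le a^2+b^2$, these terms contribute at most
$$353\sum_{(z,w)\in\mathcal G}p_z^2p_w^2\le353\Big(\sum_zp_z^2\Big)^2.$$
In the other terms, expand the four polynomials. Every resulting frequency has length at least $H/2-4H/16=H/4$. The absolute values of the coefficients sum to at most $W^4$. This proves (3.2). $\square$

Suppose $|\hat\mu(v)|\le C|v|^{-\alpha}$ for some $\alpha>0$. Take the $P_z$ constant, so that $W\le r^{1/2}\|f\|_2$. Then (2.2, 3.2) give
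$$\|f\|_{L^4(\mu)}\le C_\mu\|f\|_2\quad\text{for every Laplace eigenfunction }f.\tag{3.3}$$
The finitely many small eigenvalues are covered by $\|f\|_\infty\le r^{1/2}\|f\|_2$.

*Remark.* The same argument shows that Zygmund's $L^4$ inequality holds, with a uniform constant, for the average over any disc of radius between $\lambda^{-1/101}$ and $1$.

We now turn to regular arcs.

**Lemma 3.2.** *Let $\gamma$ be regular of width $\omega$, and let $v\ne0$. With absolute constants, every $\psi\in C^1[0,L]$ satisfies*
$$\Big|\int\psi\,e^{iv\cdot\gamma}d\sigma\Big|\le C\Big(\sup|\psi|+\int_0^L|\psi'|dt\Big)(\omega|v|)^{-1/2},\tag{3.4}$$
*and every $P(x)=a+a'e^{iv\cdot x}$ satisfies*
$$\|P\|^2_{L^2(\sigma)}\ge c\min(1,\omega|v|)^2(|a|^2+|a'|^2),\qquad\sup_\gamma|P|\le C\|P\|_{L^2(\sigma)}.\tag{3.5}$$

*Proof.* Let $\Phi=v\cdot\gamma$. Then $\Phi'=|v|\cos\theta(t)$ with $\kappa\le|\theta'|\le2\kappa$. So $\theta$ is monotone, and its range has length between $\kappa L$ and $2$.

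Cut $[0,L]$ at the points where $\theta\in\frac\pi4\mathbb Z$. There are at most four pieces. On each, $\Phi'$ is monotone, and either $|\Phi'|\ge|v|/\sqrt2$ or $|\Phi''|\ge\kappa|v|/\sqrt2$. Van der Corput's lemma gives the factor $(L|v|)^{-1}\le(\omega|v|)^{-1}$ in the first case and $(\omega|v|)^{-1/2}$ in the second. Since (3.4) is trivial for $\omega|v|\le1$, it follows in general.

Let $\rho=\max|\Phi'|$. Then
$$\rho\ge|v|\sin(\kappa L/2)\ge|v|\kappa L/3,\qquad|\Phi''|\le2\kappa|v|\le6\rho/L.$$
Hence $|\Phi'|\ge\rho/2$ on an interval $I$ of length $L/12$, and $\Phi(I)$ has length at least $\rho L/24$.

The mean of $e^{is}$ over an interval of length $\ell$ has modulus at most $1-c\min(1,\ell)^2$. Therefore
$$\|P\|_{L^2(\sigma)}^2\ge\frac1{\rho L}\int_{\Phi(I)}|a+a'e^{is}|^2ds\ge c\min(1,\rho L)^2(|a|^2+|a'|^2).\tag{3.6}$$
As $\rho L\ge\omega|v|/3$, this gives the first part of (3.5). Two values of $P$ on $\gamma$ differ by at most $|a'|\min(2,\rho L)$, which is at most $C\|P\|_{L^2(\sigma)}$ by (3.6). This gives the second part. $\square$

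For a function $g$ on $[0,L]$ and $0<h<L$, define
$$M_hg(t)=\frac1h\int_t^{t+h}g(s)\,ds\quad(0\le t\le L-h),\tag{3.7}$$
and $M_hg(t)=0$ for $t>L-h$. This is a contraction of $L^2(\sigma)$. We write $M_hf$ for $M_h(f\circ\gamma)$.

**Proposition 3.3.** *There is an absolute constant $K\geq 1$ with the following property. Let $\lambda\ge\lambda_0(\Lambda)$, let $f$ have frequencies in $S_\lambda$, and let $\gamma$ be regular with $\omega\ge\lambda^{-1/1000}$. Then*
$$c_\Lambda\,\omega\|f\|_2\le\|f\|_{L^2(\sigma)}\le2\|f\|_2,\tag{3.8}$$
$$\|f\|_{L^4(\sigma)}\le K\|f\|_{L^2(\sigma)}.\tag{3.9}$$
*If $h=AL/(\omega\lambda)$ with $1\le A\le\log\lambda$, then also*
$$\|M_hf\|_{L^2(\sigma)}\le KA^{-1/2}\|f\|_{L^2(\sigma)}.\tag{3.10}$$

*Proof.* Normalize $\|f\|_2=1$. Join two points of $S_\lambda$ if their distance is at most $H/16$. By (2.3), each connected cluster has at most two points.

Choose one point $z$ in each cluster. This writes $f$ in the form (3.1), summed over the chosen points, with $W\le r^{1/2}$. Each $P_z$ is constant or is a two-term sum as in Lemma 3.2. Put
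$$X^2=\sum_z\|P_z\|_{L^2(\sigma)}^2.$$
From (3.5),
$$c_\Lambda\,\omega\le X\le\sqrt2,\qquad\sum_zp_z^2\le CX^2.\tag{3.11}$$

The interactions between clusters are controlled by $\eta=r^2(\omega H)^{-1/2}$. By (2.2) and the lower bound on $\omega$,
$$\eta\le r^2\lambda^{-1/2000}\omega^4\le\lambda^{-1/3000}X^4\tag{3.12}$$
for large $\lambda$. Points in different clusters are more than $H/16$ apart. So (3.4) and (3.2) give
$$\|f\|_{L^2(\sigma)}^2=X^2+O(\eta),\qquad\|f\|^4_{L^4(\sigma)}\le CX^4+C\eta.$$
This proves (3.8, 3.9), and also $X\le2\|f\|_{L^2(\sigma)}$.

To prove (3.10), let
$$\chi(s)=\int_0^1e^{isu}du,\qquad\chi_z(t)=\chi(h\,z\cdot\gamma'(t)).$$
On $[t,t+h]$, replace $z\cdot\gamma$ by its linear approximation at $t$ and $P_z(\gamma)$ by its value at $t$. The errors in the phases are at most $\lambda\kappa h^2=A^2/(\omega\lambda)$ and $Hh\le AH/(\omega\lambda)$. Thus for $t\le L-h$,
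$$M_hf(t)=\sum_zP_z(\gamma(t))\chi_z(t)e^{iz\cdot\gamma(t)}+O\Big(\frac{r^{1/2}A^2H}{\omega\lambda}\Big).\tag{3.13}$$
The error term is $o(A^{-1/2}X)$.

We have $|\chi_z|\le1$ and $\int|\chi_z'|dt\le2\kappa Lh\lambda=2A$. Moreover $|\chi(s)|\le\min(1,2/|s|)$. Changing variables to the angle $\theta$ between $z$ and $\gamma'$,
$$\int|\chi_z|^2d\sigma\le\frac1{\kappa L}\int_0^{2\pi}\min\Big(1,\frac2{h\lambda|\cos\theta|}\Big)^2d\theta\le\frac C{\kappa Lh\lambda}=\frac CA.\tag{3.14}$$

Now integrate the squared modulus of the sum in (3.13). The diagonal terms contribute at most $CX^2/A$, by (3.11, 3.14). The other terms contribute $O(A\eta)=o(X^2/A)$, by (3.4) with $\psi=\chi_z\overline{\chi_{z'}}$. This proves (3.10). $\square$

## 4. Singular set and effective Hill operator

In this section $\mathbb T$ is rational and $V$ is any real bounded potential. Parts (a, b) of the Theorem are unaffected by a dilation. So we assume $|\xi|^2\in\mathbb Z$ for all $\xi\in\Lambda$, and hence $2\xi\cdot\xi'\in\mathbb Z$ for all $\xi,\xi'\in\Lambda$. We fix a regular arc $\gamma$. Constants may depend on $\Lambda$, $V$ and $\gamma$.

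In the Fourier basis, (1.1) reads
$$(|\xi|^2-\lambda^2)\hat\phi(\xi)=-\sum_{k\in\Lambda}\hat V(k)\hat\phi(\xi-k).\tag{4.1}$$
The right side has $\ell^2$ norm at most $\|V\|_\infty$. In particular $\hat\phi\in\ell^1$ and $\phi$ is continuous.

Let $\phi_n$ be the part of $\phi$ with frequencies on $|\xi|^2=n$. By (4.1) and the Cauchy–Schwarz inequality, for $D\ge1$,
$$\sum_{|n-\lambda^2|>D}\|\phi_n\|_2\le2\|V\|_\infty D^{-1/2},\qquad\sum_n\|\phi_n\|_2\le2+2\|V\|_\infty.\tag{4.2}$$
Summing (3.3) over $n$, we obtain
$$\|\phi\|_{L^4(\mu)}\le C_\mu(2+2\|V\|_\infty)\tag{4.3}$$
for every $\mu$ with power Fourier decay. By (3.4) this includes $\mu=\sigma$.

The rest of the section proves the corresponding lower bound.

**Proposition 4.1.** *There are $c,\lambda_0>0$ such that $\|\phi\|_{L^2(\sigma)}\ge c$ for all solutions of (1.1) with $\lambda\ge\lambda_0$.*

Fix $D\ge1$ and consider the annulus
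$$\mathcal S=\{\xi\in\Lambda\mid\,||\xi|^2-\lambda^2|\le D\}.\tag{4.4}$$
Call $\xi\in\mathcal S$ *singular* if at least two other points of $\mathcal S$ lie within distance $\lambda^{1/4}$ of $\xi$. Let $\Sigma$ be the set of singular points. As in [W, sect. 2], they lie near finitely many rational directions.

**Lemma 4.2.** *For large $\lambda$ and each $\xi\in\Sigma$, there is a primitive $b\in\Lambda$ with*
$$|b|^2\le4D,\qquad|2\xi\cdot b|\le10D^2.\tag{4.5}$$
*Consequently $\#\Sigma$ is bounded independently of $\lambda$.*

*Proof.* Let $\xi+k$ and $\xi+k'$ be two other points of $\mathcal S$, with $|k|,|k'|\le\lambda^{1/4}$. Then
$$|2\xi\cdot k+|k|^2|\le2D,\qquad|2\xi\cdot k'+|k'|^2|\le2D.\tag{4.6}$$
If $k$ and $k'$ were independent, their determinant would be bounded below in modulus. Cramer's rule would then give $|\xi|\le C\lambda^{1/4}(D+\lambda^{1/2})$, which is false for large $\lambda$. So $k=jb$ and $k'=j'b$, with $b$ primitive and $j\ne j'$ nonzero integers.

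The numbers $I_j=2\xi\cdot b+j|b|^2$ and $I_{j'}$ are distinct integers. By (4.6), $|jI_j|\le 2D$ and $|j'I_{j'}|\le2D$. Hence $|b|^2\le|I_j-I_{j'}|\le4D$. One of the two integers, say $I_j$, is nonzero. Then $|j|\le2D$ and $|2\xi\cdot b|\le2D+8D^2$.

Thus $\Sigma$ lies on boundedly many lines, and on at most $2D+1$ circles. $\square$

**Lemma 4.3.** *Along any sequence of solutions of (1.1) with $\lambda\to\infty$ and $\|\phi\|_{L^2(\sigma)}\to0$,*
$$\sum_{\xi\in\Sigma}|\hat\phi(\xi)|\to0.\tag{4.7}$$

*Proof.* Suppose not. By Lemma 4.2, there is a subsequence $\phi^{(\ell)}$ with singular points $\xi_\ell$ such that $|\hat\phi^{(\ell)}(\xi_\ell)|$ is bounded below. Passing to a further subsequence, we may assume the following:

- the vector $b$ in (4.5) and the integer $\beta=2\xi_\ell\cdot b$ do not depend on $\ell$;
- $|\xi_\ell|^2-\lambda_\ell^2$ converges to some $E$;
- $a_k=\lim_\ell\hat\phi^{(\ell)}(\xi_\ell+k)$ exists for every $k\in\Lambda$.

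The last convergence also holds weakly in $\ell^2(\Lambda)$, and $a_0\ne0$.

We first find the equation satisfied by $a$. If $k\notin\mathbb Zb$, then $|\xi_\ell\cdot k|\to\infty$, because $\xi_\ell\cdot b$ is bounded and $|\xi_\ell|\to\infty$. So (4.1) at $\xi_\ell+k$ gives $a_k=0$. Taking the limit of (4.1) at $\xi_\ell+jb$, and using $\hat V\in\ell^2$, we get
$$(j^2|b|^2+\beta j+E)a_{jb}+\sum_{m\in\mathbb Z}\hat V(mb)a_{(j-m)b}=0.$$

Put $u(s)=\sum_ja_{jb}e^{ijs}$ and $V_b(s)=\sum_m\hat V(mb)e^{ims}$. The function $V_b$ is the average of $V$ over the closed geodesic $b\cdot x\equiv s \pmod{2\pi}$, so it is bounded. Hence $u\in H^2(\mathbb R/2\pi\mathbb Z)$ and
$$-|b|^2u''-i\beta u'+(E+V_b)u=0.\tag{4.8}$$

Next we show that $u(b\cdot\gamma(t))\equiv0$. For all $n\geq 0$, $\zeta\in\mathbb R^2$ and $R\ge1$,
$$\sum_{|\xi|^2=n,\ |\xi-\zeta|>R}|\xi-\zeta|^{-1}\le CR^{-1/2}.\tag{4.9}$$
This is clear for $n=0$. For $n\geq 1$, (2.3) shows that at most two points lie within $cn^{1/6}$ of $\zeta$, and they contribute at most $2/R$. Every other term is at most $(cn^{1/6}R)^{-1/2}$, and there are $O(n^{1/12})$ terms by (2.2).

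Let $\psi\in C^1[0,L]$ and $J(k)=\int\psi\,e^{ik\cdot\gamma}d\sigma$. Then
$$\int\psi\,e^{-i\xi_\ell\cdot\gamma}\phi^{(\ell)}(\gamma)\,d\sigma=\sum_k\hat\phi^{(\ell)}(\xi_\ell+k)J(k).\tag{4.10}$$
By (3.4), $|J(k)|\le C_\psi|k|^{-1/2}$. Apply the Cauchy–Schwarz inequality on each circle, followed by (4.9, 4.2). The terms with $|k|>R$ then contribute at most $C_\psi R^{-1/4}$, uniformly in $\ell$.

We can therefore pass to the limit in (4.10). The left side tends to zero by hypothesis, so
$$0=\sum_ka_kJ(k)=\int\psi\,u(b\cdot\gamma)\,d\sigma.$$
As $\psi$ is arbitrary, $u(b\cdot\gamma)\equiv0$.

Since $\gamma$ is curved, $b\cdot\gamma$ is not constant, and $u$ vanishes on an interval. Uniqueness for (4.8) gives $u=0$. This contradicts $a_0\ne0$. $\square$

*Proof of Proposition 4.1.* By (3.5) there is $c_1>0$ such that $\|P\|_{L^2(\sigma)}\ge c_1\|P\|_2$ for every trigonometric polynomial $P$ on $\mathbb T$ with at most two terms. With $C_\sigma$ as in (3.3), choose $D$ so that
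$$2\|V\|_\infty D^{-1/2}\le\min\Big(\frac12,\frac{c_1}{4C_\sigma}\Big).\tag{4.11}$$

If the proposition fails, there is a sequence as in Lemma 4.3. Let $\phi_{\rm reg}$ be the part of $\phi$ with frequencies in $\mathcal S\setminus\Sigma$. From (3.3, 4.2, 4.7, 4.11),
$$\|\phi_{\rm reg}\|_2\ge\tfrac12-o(1),\qquad\|\phi-\phi_{\rm reg}\|_{L^2(\sigma)}\le\tfrac14c_1+o(1).$$

The set $\mathcal S\setminus\Sigma$ consists of clusters of at most two points, at mutual distances greater than $\lambda^{1/4}$. So (3.4) gives
$$\|\phi_{\rm reg}\|^2_{L^2(\sigma)}\ge c_1^2\|\phi_{\rm reg}\|_2^2-C\lambda^{-1/8}\#\mathcal S.$$
The last term tends to zero by (2.2). Hence $\|\phi\|_{L^2(\sigma)}\ge c_1/4-o(1)$, a contradiction. $\square$

## 5. Proof of the Theorem

It remains to turn the norm estimates into sign changes. In the next lemma, all norms are taken with respect to $d\sigma=dt/L$.

**Lemma 5.1.** *Let $g\not\equiv0$ be real and continuous on $[0,L]$, with $\|g\|_{L^4}\le K\|g\|_{L^2}$. Then*
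$$\|g\|_{L^1}\ge K^{-2}\|g\|_{L^2}.\tag{5.1}$$
*If moreover*
$$0<h\le\frac L{32K^4},\qquad\|M_hg\|_{L^2}\le\frac{\|g\|_{L^2}}{4K^2},\tag{5.2}$$
*then $g$ changes sign at least $L/(8K^4h)$ times.*

*Proof.* Normalize $\|g\|_{L^2}=1$. Hölder's inequality gives $1\le\|g\|_{L^1}\|g\|_{L^4}^2$, which is (5.1).

Let $U$ be the set of $t\in[0,L-h]$ such that $g$ takes both signs on $[t,t+h]$. Outside $U$ we have $M_h|g|=|M_hg|$. Therefore
$$\int M_h|g|\,d\sigma\le\|M_hg\|_{L^2}+\sigma(U)^{1/2}.$$
On the other hand, Fubini's theorem gives
$$\int M_h|g|\,d\sigma\ge\int_h^{L-h}|g|\,d\sigma\ge K^{-2}-(2h/L)^{1/2}.$$
With (5.2), these imply $\sigma(U)\ge1/(4K^4)$.

Take a maximal set of points $t_j\in U$ with mutual distances greater than $h$. The intervals $[t_j-h,t_j+h]$ cover $U$, so there are at least $L/(8K^4h)$ points. The intervals $[t_j,t_j+h]$ are disjoint, and $g$ changes sign in each. $\square$

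*Proof of the Theorem.*

We begin with (c). Let $K$ be the absolute constant of Proposition 3.3, and take
$$A=16K^6,\qquad h=\frac{AL}{\omega\lambda}.$$
For $\lambda\ge\lambda_0(\Lambda)$, (3.8–3.10) show that $g=\phi\circ\gamma$ satisfies all the hypotheses of Lemma 5.1. Hence
$$N(\phi,\gamma)\ge\frac{\omega\lambda}{128K^{10}},$$
which is (1.5).

For (a, b) it suffices to treat a fixed regular arc. Indeed, the curvature is continuous. So an arc that is not a geodesic segment contains a regular arc, and an arc of nowhere zero curvature is a finite union of regular arcs. There are two cases.

(i) $V=0$. Then (a) follows from (c). The upper bound in (b) is (3.3), and the lower bound follows from (3.8, 3.9, 5.1).

(ii) $\mathbb T$ is rational and $V$ is bounded. We normalize $\Lambda$ as in sect. 4 before choosing the regular arc. By (4.3) and Proposition 4.1, for large $\lambda$,
$$\|\phi\|_{L^2(\sigma)}\ge c,\qquad\|\phi\|_{L^4(\sigma)}\le K'\|\phi\|_{L^2(\sigma)},\tag{5.3}$$
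with $K'$ independent of $\lambda$. Together with (4.3, 5.1), this proves (b).

To prove (a), fix $A\ge2$ and $D\ge1$, and let $h=AL/(\omega\lambda)$. If $|n-\lambda^2|\le D$ and $\lambda$ is large, then
$$h=\frac{A_nL}{\omega\sqrt n}\quad\text{with}\quad A/2\le A_n\le2A.$$
So (3.8, 3.10) give $\|M_h\phi_n\|_{L^2(\sigma)}\le CA^{-1/2}\|\phi_n\|_2$. For the other $n$ we use (3.3) and the fact that $M_h$ is a contraction. Summing with (4.2),
$$\|M_h\phi\|_{L^2(\sigma)}\le C(A^{-1/2}+D^{-1/2})\tag{5.4}$$
for large $\lambda$, where $C$ is independent of $A$ and $D$.

In view of (5.3), we can fix $A$ and $D$ so large that (5.2) holds for large $\lambda$, with $K'$ in place of $K$. Lemma 5.1 then gives $N(\phi,\gamma)\ge\omega\lambda/(8AK'^4)$, which proves (a). $\square$

*Proof of the Corollary.*

The lower bound is (1.3). For the upper bound we argue as in [TZ, BR2]. Choose $\tau>0$ and $B\ge1$ with $\sum_k|\hat V(k)|e^{\tau|k|}\le B$.

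For $R\geq 1$, the weight $w(\xi)=\min(e^{\tau|\xi|},R)$ satisfies $w(\xi)\le e^{\tau|k|}w(\xi-k)$. So (4.1), which holds on any torus, gives
$$\sum_{|\xi|^2>\lambda^2+2B}w(\xi)|\hat\phi(\xi)|\le\frac12\sum_\xi w(\xi)|\hat\phi(\xi)|<\infty.$$
The full sum is thus at most twice its part over $|\xi|^2\le\lambda^2+2B$. Letting $R\to\infty$, we obtain
$$\sum_\xi e^{\tau|\xi|}|\hat\phi(\xi)|\le e^{C\lambda}.$$

Hence $\phi\circ\gamma$ extends holomorphically to a fixed complex neighborhood of $[0,L]$, where it is bounded by $e^{C\lambda}$. By (1.4) on a curved subarc, its maximum modulus on $[0,L]$ is at least $c$. Map a simply connected neighborhood of $[0,L]$ conformally onto the unit disc, sending a point of maximum modulus to $0$. The image of $[0,L]$ lies in a disc of fixed radius less than $1$, so Jensen's formula bounds the number of zeros by $C\lambda$. $\square$
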